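\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A subexponential bound for 4D energy-critical NLS]{A subexponential spacetime bound for the defocusing energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$}
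\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the defocusing cubic Schr\"odinger equation in $\R\times\R^4$ with energy at most $E\ge2$ satisfy $\|u\|_{L^6_{t,x}}^6\le\exp(CE^{79/80}\log E)$. No symmetry is assumed. This replaces the tower-type bound of Ryckman and Visan by one that grows more slowly than $e^{cE}$ for every $c>0$. The main step shows that an amount $H$ of energy cannot concentrate twice unless energy of order $H^{1/80}$ is left out of one of the two concentrations.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of solutions $u:\R\times\R^4\to\C$ to
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=|u|^2u,\\
u(0)=u_0\in\dot H^1(\R^4).
\end{cases}
\end{equation}
The flow conserves the energy
$$
E(u)=\int_{\R^4}\tfrac12|\nabla u|^2+\tfrac14|u|^4\,dx.
$$
The rescaling $u\mapsto\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)$ preserves the equation, the energy, and the $L^6_{t,x}$-norm. For a set of times $J$ we put
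$$
\cS(J):=\int_J\int_{\R^4}|u|^6\,dx\,dt.
$$
By the local theory \cite{CW}, a solution continues for as long as $\cS$ stays finite, and it scatters if $\cS(\R)<\infty$.

Large solutions of energy-critical Schr\"odinger equations were first treated under spherical symmetry, by Bourgain \cite{B} and Grillakis \cite{G}. Tao \cite{T} extended these results to all dimensions and bounded the spacetime norm of radial solutions by $C\exp(CE^C)$. The symmetry assumption was removed by Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} in dimension three, by Ryckman and Visan \cite{RV} in dimension four, and by Visan \cite{V1} in higher dimensions. For \eqref{nls}, the bound in \cite{RV} is
$$
\|u\|_{L^6_{t,x}}\le C\uparrow\uparrow\uparrow\uparrow CE^C
$$
in Knuth's arrow notation. Visan's later proof \cite{V2} uses concentration compactness and gives no explicit constant. We know of no published improvement of this bound for general data.

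Our result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $E\ge2$ and $E(u_0)\le E$, then \eqref{nls} has a unique global solution $u\in C^0_t\dot H^1_x\cap L^6_{t,x}$, and
\begin{equation}\label{bound}
\int_\R\int_{\R^4}|u(t,x)|^6\,dx\,dt\le\exp\bigl(CE^{79/80}\log E\bigr).
\end{equation}
\end{theorem}

Thus general solutions obey a better bound than the one \cite{T} gives for radial solutions. We do not reach the polynomial bound suggested at the end of \cite{RV}; see Section~\ref{S:rem}.

\subsection{Outline of the proof of Theorem \ref{main}}
The local theory and the stability lemma reduce the theorem to an a priori estimate for Schwartz solutions; see \cite[Sections 1.1 and 3]{RV}. We therefore fix a Schwartz solution $u$ on a compact interval $I$ with $E(u)\le E$, and bound $\cS(I)$. We may assume that $E$ exceeds any given absolute constant. We use three parameters,
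$$
\delta:=E^{-500},\qquad \Lambda:=E^{C_0},\qquad K:=\Lambda^4,
$$
where $C_0$ is a large absolute constant.

In Section~\ref{S:act} we attach to each interval $J$ an \emph{active energy} $\cA(J)\le2E$. It measures the kinetic energy that remains once we discard all waves that are too slow or too dispersed to interact with $u$ during $J$. If $\cA(J)$ is small, then $\cS(J)\le1$.

The plan is to cut an interval into $E^C$ pieces on which either the active energy is smaller or $\cS$ is bounded, and then to repeat. Removing energy in steps goes back to \cite{B}, and the related nested interval argument is in \cite{B,T}. If each step removes only a bounded amount of energy, such a scheme cannot give a bound below $e^{cE}$. We show that a step which starts from active energy $H$ removes $cH^{1/80}$.

To see why, suppose that all but $\eps$ of the active energy is concentrated near each of two well separated times. At both times the mass and the momentum of the active part of $u$ are controlled by $\eps$, however large $H$ may be. Morawetz inequalities between these times then hold with constants that do not depend on $H$. They show that the nonlinearity is weak at a typical intermediate time. The energy of the first concentration therefore disperses and cannot feed the second. This is carried out in Section~\ref{S:two}, and the steps are counted in Section~\ref{S:ind}.

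The interaction Morawetz inequality gives too little weight to small bubbles for our purpose. In Section~\ref{S:mor} we use instead a Morawetz weight defined by optimal transport. The model is Serre's compensated integrability \cite{S}, which uses Brenier's map to bound $\iint\rho^{1/d}p$ for a gas of density $\rho$ and pressure $p$. The Schr\"odinger stress tensor has an additional term of no fixed sign. We treat it by integrating the twice differentiated Monge--Amp\`ere equation, a method used by Kolesnikov \cite{Ko}.

We also borrow the classical Morawetz inequality \cite{LS}, the removal of low frequencies in such inequalities \cite{CKSTT,RV}, and their use for solutions perturbed by a free wave \cite{DLM,KMV}. Pairing the Duhamel integrals over the past and the future is the double Duhamel trick of \cite{CKSTT}; see \cite{KV} and, in dimension four, \cite{D}.

\subsection{Notation}
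Implicit constants in $\lesssim$ and $\sim$ are absolute unless we say otherwise. In particular they do not depend on $E$. Intervals are compact and have positive length. We write $\|\cdot\|_p$ for the norm of $L^p(\R^4)$, and $\langle g,h\rangle=\Re\int g\cdot\bar h\,dx$. For matrices, $A:A'=\sum A_{kl}A'_{kl}$.

For $N>0$, the operator $P_{\le N}$ has multiplier $\varphi(\xi/N)$, where $\varphi$ is smooth and radial, $0\le\varphi\le1$, $\varphi=1$ for $|\xi|\le1$, and $\varphi=0$ for $|\xi|\ge2$. We set $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$, and use Bernstein's inequalities freely. We also put
$$
k_N(x):=cN^4(1+|Nx|^2)^{-4},\qquad \int k_N=1.
$$
The kernels of $P_N$ and $P_{\le N}$ are $O(k_N)$, and $|\nabla^nk_N|\lesssim_nN^nk_N$. Two exponents are fixed throughout:
$$
q:=\tfrac{100}{99},\qquad r:=\tfrac{100}{49},\qquad\text{so that}\quad \tfrac1q=\tfrac12+\tfrac1r.
$$
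The dispersive estimate gives
\begin{equation}\label{disp}
\|e^{it\Delta}g\|_\infty\lesssim|t|^{-2}\|g\|_1,\qquad \|e^{it\Delta}g\|_{q'}\lesssim|t|^{-49/25}\|g\|_q.
\end{equation}

Finally, let $F:=|u|^2u$ and $f(t):=e^{-it\Delta}\nabla u(t)\in L^2(\R^4;\C^4)$. Duhamel's formula, conservation of energy, and H\"older's inequality give
\begin{equation}\label{basic}
f'=-ie^{-it\Delta}\nabla F,\qquad \|f\|_2^2+\tfrac12\|u\|_4^4=2E(u),\qquad \|\nabla F\|_1\lesssim E.
\end{equation}

\section{Strichartz estimates and active energy}\label{S:act}

We need the small data theory in the following form.

\begin{lemma}[Small free evolution]\label{L:small}
There is an absolute constant $\delta_0\in(0,1)$ such that the following holds. If $t_0\in J\subset I$ and $f(t_0)=g+h$, where
$$
\|g\|_2^2\le\delta_0,\qquad \|h\|_2^5\,\|e^{it\Delta}h\|_{L^1_tL^\infty_x(J\times\R^4)}\le\delta_0,
$$
then $\cS(J)\le1$.
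\end{lemma}

\begin{proof}
Let $W=L^6_tL^{12/5}_x(J\times\R^4)$. Apply the Strichartz estimate \cite{KT} to $g$, and the inequality $\|\cdot\|_{12/5}^6\le\|\cdot\|_2^5\|\cdot\|_\infty$ to $e^{it\Delta}h$. This gives $\|e^{it\Delta}f(t_0)\|_W\lesssim\delta_0^{1/6}$. Since $\|u\|_6\lesssim\|\nabla u\|_{12/5}$, the inhomogeneous Strichartz estimate yields
$$
\|\nabla u\|_W\lesssim\delta_0^{1/6}+\|\nabla F\|_{L^2_tL^{4/3}_x}\lesssim\delta_0^{1/6}+\|\nabla u\|_W^3.
$$
The same holds on subintervals containing $t_0$, so a continuity argument finishes the proof.
\end{proof}

\begin{definition}
For an interval $J\subset I$, let $\cC_J$ be the closure in $L^2(\R^4;\C^4)$ of the convex set
$$
\Bigl\{\int_Je^{-is\Delta}\Gamma(s)\,ds:\ \Gamma\in C_c^\infty(J^\circ\times\R^4;\C^4),\ \|\Gamma\|_{L^1_{t,x}}\le\Lambda|J|\Bigr\}.
$$
For $t\in J$, let $y(t,J)$ be the point of $\cC_J$ nearest to $f(t)$, and set
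$$
\zeta(t,J):=f(t)-y(t,J),\qquad \kappa(t,J):=\|f(t)\|_2^2-\|\zeta(t,J)\|_2^2.
$$
The \emph{active energy} of $J$ is $\cA(J):=\sup_{t\in J}\kappa(t,J)$.
\end{definition}

These notions are compatible with scaling, time translation, and time reversal.

\begin{lemma}[Properties of the active energy]\label{L:act}
Let $t\in J\subset I$.
\begin{enumerate}
\item[(i)] If $g\in\cC_J$ and $s\notin J$, then
$$
\|e^{is\Delta}g\|_\infty\lesssim\Lambda|J|\dist(s,J)^{-2},\qquad \|P_{\le N}g\|_2\lesssim\Lambda|J|N^2.
$$
\item[(ii)] We have $\|y(t,J)\|_2^2\le\kappa(t,J)\le2E$. For $s\in J$,
$$
\|e^{is\Delta}\zeta(t,J)\|_\infty\le\frac{E}{\Lambda|J|},\qquad \|\zeta(t,J)-\zeta(s,J)\|_2^2\lesssim\frac{E^2}\Lambda.
$$
\item[(iii)] If $t\in J'\subset J$, then $\|y(t,J)-y(t,J')\|_2^2\le\kappa(t,J)-\kappa(t,J')$.
\item[(iv)] If $f(t)=g+h$, then $\kappa(t,J)\le\|g\|_2^2+2\Lambda|J|\sup_{s\in J}\|e^{is\Delta}h\|_\infty$.
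\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{disp} and Bernstein's inequality. For the other parts write $y=y(t,J)$ and $\zeta=\zeta(t,J)$. The nearest point property and duality give
\begin{equation}\label{proj}
\langle\zeta,y\rangle=\sup_{g\in\cC_J}\langle\zeta,g\rangle,\qquad
\sup_{g\in\cC_J}\langle h,g\rangle=\Lambda|J|\sup_{s\in J}\|e^{is\Delta}h\|_\infty\quad(h\in L^2).
\end{equation}
Since $\kappa(t,J)=\|y\|_2^2+2\langle\zeta,y\rangle\le2E$, we obtain all but the last claim of (ii). Let $\zeta'=\zeta(s,J)$. By \eqref{proj}, $\langle\zeta-\zeta',y-y(s,J)\rangle\ge0$. Hence, by \eqref{basic},
$$
\|\zeta-\zeta'\|_2^2\le\langle\zeta-\zeta',f(t)-f(s)\rangle\lesssim\frac{E}{\Lambda|J|}\,E|J|.
$$
For (iii), note that $y':=y(t,J')\in\cC_{J'}\subset\cC_J$. Thus $\langle\zeta,y-y'\rangle\ge0$, and
$$
\|\zeta(t,J')\|_2^2=\|\zeta+y-y'\|_2^2\ge\|\zeta\|_2^2+\|y-y'\|_2^2.
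$$
For (iv), use $\kappa(t,J)=2\langle f(t),y\rangle-\|y\|_2^2\le\|g\|_2^2+2\langle h,y\rangle$ and \eqref{proj}.
\end{proof}

Taking $g=y(t,J)$ and $h=\zeta(t,J)$ in Lemma~\ref{L:small}, we see that
\begin{equation}\label{base}
\cA(J)\le\delta_0\quad\Longrightarrow\quad\cS(J)\le1.
\end{equation}

\section{Transport Morawetz inequality}\label{S:mor}

In this section all spacetime norms are taken over $[0,1]\times\R^4$. For a function $\psi$ put
$$
\rho[\psi]=|\psi|^2,\qquad j[\psi]=2\Im(\bar\psi\nabla\psi),\qquad \Sigma[\psi]=4\Re(\nabla\bar\psi\otimes\nabla\psi).
$$
If $i\psi_t+\Delta\psi=\mathcal N$, then direct differentiation gives
\begin{equation}\label{laws}
\begin{aligned}
\partial_t\rho+\dv j&=2\Im(\bar\psi\mathcal N),\\
\partial_tj+\dv(\Sigma-D^2\rho)&=2\Re(\mathcal N\nabla\bar\psi-\psi\nabla\bar{\mathcal N}).
\end{aligned}
\end{equation}
We consider a Schwartz function $v$ on $[0,1]\times\R^4$ whose densities $\rho,j,\Sigma$ satisfy
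\begin{equation}\label{system}
\partial_t\rho+\dv j=S,\qquad \partial_tj+\dv(\Sigma-D^2\rho)+\nabla p=\cF,\qquad p\ge\tfrac1{32}\rho^2,
\end{equation}
where $S$, $p$, and $\cF$ are real and Schwartz. A \emph{weight} is a smooth convex function $a$ on $\R^4$ with $|\nabla a|\le1$ and bounded Hessian. Set
$$
\cP:=\|\cF\|_{L^1_{t,x}}+\sup_{a\text{ weight}}\ \max_{t\in\{0,1\}}\Bigl|\int j(t)\cdot\nabla a\,dx\Bigr|,
$$
and let $B$ be any number with
\begin{equation}\label{B}
B\ge\cP+\|\rho\|_{L^\infty_tL^1_x}+\|S\|_{L^1_{t,x}}+\|\nabla S\|_{L^1_{t,x}}.
\end{equation}
The main estimate of the section is

\begin{proposition}[Transport Morawetz estimate]\label{P:mor}
For dyadic $N\ge2$,
$$
\|P_{\le1}\rho\|_{L^2_{t,x}}^2\lesssim B^{5/4},\qquad \|P_N\rho\|_{L^2_{t,x}}^2\lesssim B^{5/4}N^{-1/2}\log N.
$$
In particular, $\|\rho\|_{L^2_{t,x}}^2\lesssim B^{5/4}$.
\end{proposition}

\subsection{Morawetz estimates with a fixed weight}

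\begin{lemma}[Local smoothing]\label{L:ls}
For all $N>0$ and $x_0\in\R^4$,
\begin{equation}\label{ls}
\int_0^1\bigl(k_N*|\nabla v|^2\bigr)(t,x_0)\,dt\lesssim N^3\cP.
\end{equation}
If $0<\nu\le1$, $b=e^{it\Delta}b_0$, and $b_0$ is a Schwartz function with Fourier support in $|\xi|\le2\nu$, then
\begin{equation}\label{bil}
\|b\nabla v\|_{L^2_{t,x}}^2\lesssim\nu\cP\|\nabla b_0\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $a=(N^{-2}+|x-x_0|^2)^{1/2}$. In $\R^4$,
$$
-\Delta^2a=3a^{-3}+6N^{-2}a^{-5}+15N^{-4}a^{-7}\ge0,
$$
and $D^2a\ge N^{-2}a^{-3}\Id\gtrsim N^{-3}k_N(x-x_0)\Id$. We obtain \eqref{ls} by integrating in time the identity
$$
\frac d{dt}\int j\cdot\nabla a=\int\bigl(\Sigma:D^2a-\rho\Delta^2a+p\Delta a+\cF\cdot\nabla a\bigr).
$$

For $N\le4$ and $t\in[0,1]$, the kernel of $e^{it\Delta}P_{\le2N}$ is $O(k_N)$. Therefore $|P_Nb(t)|^2\lesssim k_N*|P_Nb_0|^2$, and \eqref{ls} gives
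$$
\|(P_Nb)\nabla v\|_{L^2_{t,x}}^2\lesssim N^3\cP\|P_Nb_0\|_2^2\lesssim N\cP\|\nabla b_0\|_2^2.
$$
Take square roots and sum over dyadic $N\le4\nu$.
\end{proof}

The next lemma will be used to estimate $\cP$.

\begin{lemma}\label{L:end}
If $a$ is a weight and $\psi_1,\psi_2$ are Schwartz, then
$$
\Bigl|\int j[\psi_1+\psi_2]\cdot\nabla a\Bigr|\lesssim\mu_1+\mu_2,\qquad\text{where }\mu_i:=\|\psi_i\|_2\|\nabla\psi_i\|_2.
$$
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the cross term $T=\int\bar\psi_1\nabla\psi_2\cdot\nabla a$. Directly, $|T|\le\|\psi_1\|_2\|\nabla\psi_2\|_2$. We also have $\Delta a\ge0$ and $\int|\psi_i|^2\Delta a\le2\mu_i$, so an integration by parts gives
$$
|T|\le\|\nabla\psi_1\|_2\|\psi_2\|_2+2\sqrt{\mu_1\mu_2}.
$$
One of $\|\psi_1\|_2\|\nabla\psi_2\|_2$ and $\|\nabla\psi_1\|_2\|\psi_2\|_2$ is at most $\sqrt{\mu_1\mu_2}$.
\end{proof}

\subsection{The transport weight}
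Let $\gamma$ be the probability measure on the unit ball of $\R^4$ with density proportional to $e^{-|\xi|^2/2}$. Let $\varrho$ be a smooth positive function on $\R^4$ with finite mass $M$ and finite second moment. Assume that $\nabla\log\varrho$ and $D^2\log\varrho$ are bounded. We use three published facts.
\begin{itemize}
\item There is a convex function $a$ such that $\nabla a$ pushes $\varrho\,dx$ forward to $M\gamma$. The coupling $\xi=\nabla a(x)$ maximizes $\int x\cdot\xi\,d\pi$ among all couplings $\pi$ of these two measures \cite{Br}.
\item The function $a$ is smooth, and $\nabla a$ is a diffeomorphism from $\R^4$ onto the open unit ball \cite[Theorem 1]{CF}.
\item The Hessian $D^2a$ is bounded. This is Caffarelli's contraction theorem \cite{Ca}; a version allowing a target supported on a convex set is \cite[Theorem 1 and Assumption 1]{CP}.
\end{itemize}
Thus $a$ is a weight, which we call the \emph{transport weight} of $\varrho$. It solves
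\begin{equation}\label{MA}
cMe^{-|\nabla a|^2/2}\det D^2a=\varrho,\qquad\text{so that}\qquad\det D^2a\sim\varrho/M.
\end{equation}

\begin{lemma}\label{L:quantum}
The transport weight satisfies
$$
\int D^2a:D^2\varrho\le\frac45\int D^2a:\frac{\nabla\varrho\otimes\nabla\varrho}{\varrho}.
$$
\end{lemma}

\begin{proof}
Write $A=D^2a$, $A^{-1}=(a^{ij})$, and $\ell=\log\varrho$. Subscripts denote derivatives, and repeated indices are summed. The cofactor matrix of $A$ is divergence free, so \eqref{MA} gives $\partial_i(\varrho a^{ij})=-\varrho a_j$. Hence
$$
\mathcal L\phi:=a^{ij}\phi_{ij}-a_i\phi_i=\varrho^{-1}\partial_i(\varrho a^{ij}\phi_j).
$$
Differentiating the logarithm of \eqref{MA} once and twice, we find
$$
\ell_k=a^{ij}a_{ijk}-a_ia_{ik},\qquad \mathcal La_{kl}=\ell_{kl}+a^{im}a^{jn}a_{ijk}a_{mnl}+(A^2)_{kl}.
$$
Consequently
\begin{equation}\label{bochner}
\tfrac12\mathcal L|A|^2=A:D^2\ell+X+Y,
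\end{equation}
where
$$
X=a_{kl}a^{im}a^{jn}a_{ijk}a_{mnl}+\tr A^3,\qquad Y=a^{ij}a_{kli}a_{klj}.
$$
At a given point, diagonalize $A$, with eigenvalues $\lambda_i>0$. Cauchy--Schwarz for a sum of five terms and $|\nabla a|\le1$ give
$$
A\nabla\ell\cdot\nabla\ell=\sum_k\lambda_k\Bigl(\sum_i\frac{a_{iik}}{\lambda_i}-\lambda_ka_k\Bigr)^2\le5X.
$$

Let $\chi$ be a cutoff equal to $1$ for $|x|\le R$ and supported in $|x|\le2R$, with $|\nabla\chi|\lesssim R^{-1}$. Then
$$
\tfrac12\int\chi^2\varrho\,\mathcal L|A|^2=-2\int\varrho\chi a^{ij}\chi_ia_{kl}a_{klj}\le\int\chi^2\varrho Y+\int\varrho|A|^2a^{ij}\chi_i\chi_j.
$$
By \eqref{MA}, the last integral is $\lesssim M\|A\|_\infty^2R^{-2}\int_{|x|\le2R}\tr\cof A$. The map $x\mapsto x+R\nabla a(x)$ is injective and sends $\{|x|\le2R\}$ into $\{|x|\le3R\}$. So
$$
R^3\int_{|x|\le2R}\tr\cof A\le\int_{|x|\le2R}\det(\Id+RA)\lesssim R^4,
$$
and the integral in question tends to zero as $R\to\infty$. Now \eqref{bochner} yields
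$$
\tfrac15\int\varrho A\nabla\ell\cdot\nabla\ell\le-\int\varrho A:D^2\ell.
$$
Since $-\varrho D^2\ell=\varrho^{-1}\nabla\varrho\otimes\nabla\varrho-D^2\varrho$, this is the claim.
\end{proof}

\subsection{Proof of Proposition \ref{P:mor}}
Fix a dyadic $N\ge1$. The transport argument needs exact conservation of mass. We arrange this by adding free waves that carry away the mass lost by $v$ and bring in the mass that it gains.

\smallskip\noindent\emph{Step 1: removing the source.}
Let $G_s$ be the heat kernel at time $s$. Put $S_1=S$, and $S_L=S-S*G_{3L^{-2}}$ for dyadic $2\le L\le N$. Then
$$
S*G_{N^{-2}}=\sum_{1\le L\le N}S_L*G_{L^{-2}},\qquad \|S_L\|_{L^1_{t,x}}\lesssim B/L.
$$
Write $S_L=S_L^+-S_L^-$ for the decomposition into positive and negative parts. The free wave $\psi_L(t):=e^{it\Delta}(G_{L^{-2}})^{1/2}$ is real at $t=0$, and satisfies $\|\psi_L\|_2=1$ and $\|\nabla\psi_L\|_2\lesssim L$.

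Let $\cI[\psi]:=\nabla\rho[\psi]\otimes\nabla\rho[\psi]/\rho[\psi]$, interpreted as $0$ where $\psi=0$. For each $X\in\{\rho,j,\Sigma,\cI\}$ define
\begin{align*}
X^{\rm free}(t)&:=\sum_{1\le L\le N}\Bigl(\int_0^tS_L^-(s)*X[\psi_L(t-s)]\,ds+\int_t^1S_L^+(s)*X[\psi_L(t-s)]\,ds\Bigr),\\
\tilde X&:=k_N*\bigl(G_{N^{-2}}*X[v]+X^{\rm free}\bigr).
\end{align*}
Also put $\tilde k=k_N*G_{N^{-2}}$, $\tilde p=\tilde k*p$, and $\tilde\cF=\tilde k*\cF$. Note that $\tilde k\sim k_N$ pointwise. We have $\rho[\psi_L(0)]=G_{L^{-2}}$ and $j[\psi_L(0)]=0$, so \eqref{laws} and \eqref{system} give
\begin{equation}\label{tilde}
\partial_t\tilde\rho+\dv\tilde j=0,\qquad \partial_t\tilde j+\dv(\tilde\Sigma-D^2\tilde\rho)+\nabla\tilde p=\tilde\cF.
\end{equation}
The mass $\tilde M=\int\tilde\rho$ is constant and $\tilde M\lesssim B$. We may assume $\tilde M>0$. If $a$ is a weight, then so is $\tilde k*a$. Therefore, for $t=0,1$,
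\begin{equation}\label{ends}
\Bigl|\int\tilde j(t)\cdot\nabla a\Bigr|\lesssim\cP+\sum_{1\le L\le N}L\|S_L\|_{L^1_{t,x}}\lesssim B\log(2N).
\end{equation}

For any smooth $\psi$, the block matrices
$$
\begin{pmatrix}\rho&j^T\\ j&\Sigma-\cI\end{pmatrix},\qquad\begin{pmatrix}\rho&\nabla\rho^T\\ \nabla\rho&\cI\end{pmatrix}
$$
are nonnegative; where $\psi\ne0$ this is seen from the polar form of $\psi$. Superposition with nonnegative coefficients preserves this property. Hence
\begin{equation}\label{super}
\tilde\Sigma-\frac{\tilde j\otimes\tilde j}{\tilde\rho}\ge\tilde\cI\ge\frac{\nabla\tilde\rho\otimes\nabla\tilde\rho}{\tilde\rho}.
\end{equation}

\smallskip\noindent\emph{Step 2: the virial inequality.}
Before convolution with $k_N$, the fields in \eqref{tilde} are continuous in $t$ and rapidly decreasing in $x$, uniformly in $t$. So $\tilde\rho$ is comparable to $(1+|x|)^{-8}$, while these fields and their spatial derivatives are $O((1+|x|)^{-8})$. The constants here depend on $v$ and $N$, but we use them only qualitatively.

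It follows that $\tilde\rho(t)$ has a transport weight $a^t$. Moreover, $V:=\tilde j/\tilde\rho$ and its first derivatives in $(t,x)$ are bounded and continuous. The flow $\Xi(t,\cdot)$ of $V$ pushes $\tilde\rho(0)$ forward to $\tilde\rho(t)$, and \eqref{tilde} gives
$$
\tilde\rho(\partial_tV+V\cdot\nabla V)=\tilde\cF-\dv\Pi,\qquad \Pi:=\tilde\Sigma-\frac{\tilde j\otimes\tilde j}{\tilde\rho}-D^2\tilde\rho+\tilde p\,\Id.
$$

For a coupling $\pi$ of $\tilde\rho(0)\,dx$ and $\tilde M\gamma$, set
$$
\Phi_\pi(t):=\int\Xi(t,x)\cdot\xi\,d\pi(x,\xi),\qquad\text{and let}\quad\Phi:=\sup_\pi\Phi_\pi.
$$
The $\Phi_\pi$ are $C^2$ with uniformly bounded second derivatives, so $\Phi$ is semiconvex. At time $t$ the supremum is attained by the coupling $\pi_t$ given by $\xi=\nabla a^t(\Xi(t,x))$, for which
$$
\Phi_{\pi_t}'(t)=\int\tilde j\cdot\nabla a^t,\qquad \Phi_{\pi_t}''(t)=\int\bigl(\Pi:D^2a^t+\tilde\cF\cdot\nabla a^t\bigr).
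$$
Since $\Phi_{\pi_t}$ touches $\Phi$ from below at $t$, we have $\Phi''(t)\ge\Phi_{\pi_t}''(t)$ for almost every $t$. For the same reason $\Phi'(0+)\ge\Phi'_{\pi_0}(0)$ and $\Phi'(1-)\le\Phi'_{\pi_1}(1)$. Semiconvexity and \eqref{ends} now give, for the pointwise second derivative,
\begin{equation}\label{virial}
\int_0^1\Phi''(t)\,dt\le\Phi'(1-)-\Phi'(0+)\lesssim B\log(2N).
\end{equation}

\smallskip\noindent\emph{Step 3: the lower bound.}
For nonnegative matrices, $A:A'\ge4(\det A\det A')^{1/4}$. Combining this with \eqref{super}, Lemma~\ref{L:quantum}, and \eqref{MA}, we get
\begin{align*}
\int\Pi:D^2a^t&\ge\int\bigl(\tfrac15\tilde\cI+\tilde p\,\Id\bigr):D^2a^t\\
&\gtrsim B^{-1/4}\int\tilde\rho^{1/4}\,\tilde p^{3/4}\,(\tilde p+\tr\tilde\cI)^{1/4}.
\end{align*}
Let $m=k_N*\rho$ and $n=k_N*|\nabla\rho|$. Then $\tilde\rho\gtrsim m$, and Cauchy--Schwarz gives $\tilde p\gtrsim m^2$ and $\tr\tilde\cI\gtrsim n^2/m$. So \eqref{virial} implies
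\begin{equation}\label{gain}
\int_0^1\!\!\int\bigl(m^{9/4}+m^{3/2}n^{1/2}\bigr)\,dx\,dt\lesssim B^{5/4}\log(2N).
\end{equation}
We have $|P_N\rho|\lesssim\min(m,N^{-1}n)$, and hence $|P_N\rho|^2\lesssim N^{-1/2}m^{3/2}n^{1/2}$. This proves the estimate for $N\ge2$.

For $N=1$ we have $|P_{\le1}\rho|\lesssim m\lesssim B$ and $\iint m\le B$. These bounds give $\iint m^2\lesssim B^2$, while \eqref{gain} and H\"older's inequality give $\iint m^2\lesssim B^{6/5}$. Finally, $\min(B^2,B^{6/5})\le B^{5/4}$. \qed

\subsection{Control on the nonlinearity}
The next estimate gains on the kinetic energy. The high frequencies of $\rho$ are small by Proposition~\ref{P:mor}. The low frequencies cannot move quickly, so local smoothing limits the energy that they meet.

\begin{proposition}\label{P:nonlin}
We have $\|\rho\|_{L^2_tL^r_x}^2\lesssim B^{5/4}$. If $\|\nabla v\|_{L^\infty_tL^2_x}^2\le H$, then for all $0<\eta\le1$,
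$$
\|\rho\nabla v\|_{L^1_tL^q_x}^2\lesssim\eta H+\eta^{-22}(B+B^{30}).
$$
\end{proposition}

\begin{proof}
Bernstein's inequality from $L^2$ to $L^r$ costs $N^{1/25}$, and $\frac14-\frac1{25}>\frac15$. So Proposition~\ref{P:mor} gives the first claim, as well as
$$
\|P_{>L}\rho\|_{L^2_tL^r_x}^2\lesssim B^{5/4}L^{-2/5}\qquad\text{for dyadic }L\ge1.
$$
If $B\le\eta$, the second claim follows from H\"older's inequality. Otherwise we replace $B$ by $\max(B,1)$. It then suffices to prove the bound $\eta H+\eta^{-21}B^{30}$ for $B\ge1$.

Choose $L\sim(B^{5/4}/\eta)^{5/2}$, so that $P_{>L}\rho$ contributes $O(\eta H)$. The remaining part satisfies $|P_{\le L}\rho|\lesssim m:=k_L*\rho$. At each time $\|m\|_1\le B$, so
$$
\|m1_{\{m\le\eta/B\}}\|_r\le\eta^{1/2},\qquad|\{m>\eta/B\}|\le B^2/\eta.
$$
By H\"older's inequality,
\begin{equation}\label{split}
\|\rho\nabla v\|_{L^1_tL^q_x}^2\lesssim\eta H+\eta^{-1}B^2\|m\nabla v\|_{L^2_{t,x}}^2.
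\end{equation}

Put $e=k_L*|\nabla v|^2$ and $m_*(x)=\sup_tm(t,x)$. The first equation in \eqref{system} gives $|\partial_tm|\lesssim L\sqrt{me}+k_L*|S|$. By \eqref{ls},
\begin{align*}
m_*&\le\int_0^1(m+|\partial_tm|)\,dt\\
&\lesssim k_L*\int_0^1(\rho+|S|)\,dt+L^{5/2}B^{1/2}\Bigl(\int_0^1m\,dt\Bigr)^{1/2}.
\end{align*}
Hence $\|m_*\|_2^2\lesssim L^5B^2$. Since $m_*(x)\sim m_*(x')$ when $|x-x'|\le1/L$, we have $m_*^2\lesssim k_L*m_*^2$. A second use of \eqref{ls} gives
$$
\|m\nabla v\|_{L^2_{t,x}}^2\lesssim\int m_*^2\int_0^1e\,dt\,dx\lesssim L^8B^3\sim\eta^{-20}B^{28}.
$$
Insert this into \eqref{split}.
\end{proof}

\section{Preventing repeated concentration}\label{S:two}

We now return to the solution $u$. The following proposition treats two times, which the symmetries allow us to place at $0$ and $1$.

\begin{proposition}[Concentrated energy disperses]\label{P:two}
Let $[0,1]\subset J\subset I$ and $\cA(J)\le H\le2E$. Let $J_0\ni0$ and $J_1\ni1$ be subintervals of $J$ of length at most $1/K$. Suppose that
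$$
\kappa(i,J)-\kappa(i,J_i)\le\eps_i\quad(i=0,1),\qquad\text{where }\delta\le\eps_0\le\eps_1\le H,
$$
and put $\eps:=\sqrt{\eps_0\eps_1}$. Then for any $0<\eta\le1$ and $E^{-4}\le\sigma\le\frac13$ we can write
$$
f(1)=\zeta(0,J)+h+g,
$$
where
\begin{gather}
\|h\|_2^2\lesssim E,\qquad\|e^{it\Delta}h\|_\infty\lesssim\sigma Et^{-2}\quad\text{for }t\ge\tfrac34,\label{h}\\
\|g\|_2^2\lesssim\sigma^{-2}\Theta,\qquad\Theta:=\eta H+\eta^{-24}(\eps+\eps^{80}).\label{g}
\end{gather}
\end{proposition}

During the proof, spacetime norms are over $[0,1]\times\R^4$. We call a quantity \emph{negligible} if it is $O(E^C\Lambda^{-c})$ for some absolute $C,c>0$. The numbers $\eps_0$, $\eps$, $H$, and the frequency $\nu$ chosen below all lie between $E^{-500}$ and $2E$. Hence, when $C_0$ is large, negligible terms are absorbed in each of the finitely many estimates that follow.

\subsection{The setup}
We first remove the inactive part of $u$. Let $\zeta=\zeta(0,J)$, and let $\mathbb P$ be the orthogonal projection onto gradient fields. It is bounded on $L^8$ and commutes with $e^{it\Delta}$. Since $|J|\ge1$, Lemma~\ref{L:act}(ii) and interpolation show that $\sup_{t\in[0,1]}\|e^{it\Delta}\mathbb P\zeta\|_8$ is negligible.

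There is a Schwartz free wave $z=e^{it\Delta}z_0$ for which
$$
\|\nabla z_0-\mathbb P\zeta\|_2\quad\text{and}\quad\|\nabla z\|_{L^\infty_tL^8_x}\quad\text{are negligible}.
$$
To construct it, apply $P_{\le R}-P_{\le1/R}$ with $R$ large to the potential of $\mathbb P\zeta$. Then approximate in $L^2$ by Schwartz functions with Fourier support in a fixed compact set, and use Bernstein's inequality.

We have $\|\nabla z\|_2^2\lesssim E$. By interpolation and Sobolev embedding, $\|\nabla z\|_s$ is negligible for each fixed $2<s\le8$, and so is $\|z\|_s$ for each fixed $4<s\le\infty$. These bounds are uniform on $[0,1]$.

By Lemma~\ref{L:act}(ii), $e^{-it\Delta}\nabla(u-z)(t)$ differs from $\mathbb Py(t,J)$ by a negligible amount in $L^2$. Parts (i) and (iii) of that lemma give
$$
\|P_{\le\Lambda}y(i,J)\|_2\le\eps_i^{1/2}+C\Lambda^3/K.
$$
Therefore
\begin{equation}\label{data}
\|\nabla(u-z)\|_{L^\infty_tL^2_x}^2\lesssim H,\qquad\|P_{\le\Lambda}\nabla(u-z)(i)\|_2^2\lesssim\eps_i\quad(i=0,1).
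\end{equation}

Next we remove low frequencies. The cutoff is chosen in terms of the quantity to be estimated:
$$
Q:=\eps_0^2+\|u-z\|_{L^4_{t,x}}^4\lesssim E^2,\qquad\nu:=(1+Q)^{-1/4}.
$$
Define
$$
b:=e^{it\Delta}P_{\le\nu}(u-z)(0),\qquad Z:=z+b,\qquad v:=u-Z.
$$
From \eqref{data} and the Sobolev and Bernstein inequalities we obtain, uniformly in time,
\begin{equation}\label{low}
\begin{gathered}
\|\nabla b\|_2+\|b\|_4\lesssim\eps_0^{1/2},\qquad\|\nabla b\|_\infty\lesssim\nu^2\eps_0^{1/2},\\
\|Z\|_\infty\lesssim\nu\eps_0^{1/2},\qquad\|Z\|_6^3\lesssim\nu\eps_0^{3/2}.
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{v}
\|v(0)\|_2^2\lesssim\eps_0\nu^{-2},\qquad\|\nabla v\|_{L^\infty_tL^2_x}^2\lesssim H,\qquad\|v\|_{L^4_{t,x}}^4+\|b\|_{L^4_{t,x}}^4\lesssim Q.
\end{equation}

The function $v$ solves $iv_t+\Delta v=F$. Substituting $v=u-Z$ in the right sides of \eqref{laws}, we find that \eqref{system} holds with
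\begin{gather*}
S=2|u|^2\Im(\bar vZ)=-2\Im(\bar ZF),\\
p=|u|^4-2\Re(Z\bar F)+5|Z|^4,\qquad\cF=5\nabla|Z|^4-4\Re(F\nabla\bar Z).
\end{gather*}
Indeed, $2|u|^3|Z|\le\frac34|u|^4+4|Z|^4$, so $p\ge\frac14(|u|^4+|Z|^4)\ge\frac1{32}|v|^4$.

\subsection{Morawetz inequality: boundary and error terms}
We estimate the quantities in \eqref{B}, using repeatedly that $\eps_0\le Q^{1/2}\le\nu^{-2}$.

\smallskip\noindent\emph{Mass.}
Let $M=\|v\|_{L^\infty_tL^2_x}^2$. Since $|S|\lesssim|Z||v|^3+|Z|^3|v|$, we have
$$
\|S\|_{L^1_{t,x}}\lesssim M^{1/2}\bigl(\nu\eps_0^{1/2}Q^{1/2}+\nu\eps_0^{3/2}\bigr)\lesssim M^{1/2}\eps_0^{1/2}\nu^{-1}.
$$
As $M\le\|v(0)\|_2^2+\|S\|_{L^1_{t,x}}$, it follows that
\begin{equation}\label{mass}
M+\|S\|_{L^1_{t,x}}\lesssim\eps_0\nu^{-2}.
\end{equation}

\smallskip\noindent\emph{Momentum.}
Put $\mathcal R:=(|v|^3+|Z|^3)|\nabla Z|$, so that $|\cF|\lesssim\mathcal R$. The contribution of $\nabla z$ is negligible, by H\"older's inequality with $\nabla z\in L^4$. Thus
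$$
\|\mathcal R\|_{L^1_{t,x}}\lesssim\nu^2\eps_0^{1/2}M^{1/2}Q^{1/2}+\nu\eps_0^2\lesssim\eps_0\nu^{-1}.
$$
At $t=0,1$, apply Lemma~\ref{L:end} with $\psi_1=P_{\le\Lambda}v$ and $\psi_2=P_{>\Lambda}v$. By \eqref{data} and \eqref{mass}, $\mu_1\lesssim\eps/\nu$. The term $\mu_2\lesssim E/\Lambda$ is negligible. Hence $\cP\lesssim\eps/\nu$, and \eqref{bil} gives
\begin{equation}\label{bv}
\|b\nabla v\|_{L^2_{t,x}}\lesssim\eps.
\end{equation}

\smallskip\noindent\emph{Gradient of the source.}
We have $|\nabla S|\lesssim\mathcal R+|Z|(|v|^2+|Z|^2)|\nabla v|$. In the second term, every product containing $z$ is negligible, since we may put one factor of $z$ in $L^\infty$. So by \eqref{v} and \eqref{bv},
$$
\|\nabla S\|_{L^1_{t,x}}\lesssim\eps_0\nu^{-1}+\eps Q^{1/2}\lesssim\eps\nu^{-2}.
$$

\smallskip
We conclude that \eqref{B} holds with $B=C\eps(1+Q)^{1/2}$. Proposition~\ref{P:mor} then gives
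$$
Q\lesssim\eps_0^2+\|v\|_{L^4_{t,x}}^4\lesssim\eps^2+\eps^{5/4}(1+Q)^{5/8}.
$$
The power of $1+Q$ on the right is less than one, and therefore
\begin{equation}\label{QB}
Q\lesssim\eps^{5/4}+\eps^{10/3},\qquad B\lesssim\eps+\eps^{8/3}.
\end{equation}
These bounds do not involve $H$.

\subsection{Spacetime estimates on the nonlinearity and the potential energy}
For $t\in[0,1]$ set
$$
\phi(t):=\|\nabla F(t)\|_q,\qquad D(t):=\bigl(\|u(t)\|_4^4-\|u(1)\|_4^4\bigr)_+.
$$

\begin{lemma}\label{L:quiet}
We have $\bigl(\int_0^1\phi\bigr)^2+\int_0^1D\lesssim\Theta$.
\end{lemma}

\begin{proof}
Start from
$$
|\nabla F|\lesssim(|v|^2+|b|^2)(|\nabla v|+|\nabla b|)+|z|^2|\nabla(u-z)|+|u|^2|\nabla z|.
$$
The last two terms are negligible in $L^q$, because $\|z\|_{2r}$ and $\|\nabla z\|_r$ are. Proposition~\ref{P:nonlin}, \eqref{low}, and \eqref{QB} give
\begin{align*}
\||v|^2\nabla v\|_{L^1_tL^q_x}^2&\lesssim\eta H+\eta^{-22}(\eps+\eps^{80}),\\
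\|(|v|^2+|b|^2)\nabla b\|_{L^1_tL^q_x}^2&\lesssim B^{5/4}\eps+\eps^3\lesssim\eps+\eps^{80}.
\end{align*}
The remaining term $|b|^2\nabla v$ is $O(\eps H^{1/2})$ in $L^1_{t,x}$. By \eqref{bv}, it is $O(\eps^{3/2})$ in $L^1_tL^{4/3}_x$. Interpolation and Young's inequality give
$$
\||b|^2\nabla v\|_{L^1_tL^q_x}^2\lesssim(\eps^2H)^{24/25}(\eps^3)^{1/25}\le\eta H+\eta^{-24}\eps^{51}.
$$
This proves the bound on $\phi$.

For the potential energy we use the pointwise inequalities
$$
-C|Z|^3|v|\le|u|^4-|Z|^4\le C(|Z|^3|v|+|v|^4).
$$
By \eqref{low} and \eqref{mass}, $\int|Z|^3|v|\,dx\lesssim\eps_0^2$. Since $Z$ is a free wave,
$$
\Bigl|\frac d{dt}\|Z\|_4^4\Bigr|\lesssim\int|Z|^2|\nabla Z|^2\lesssim\|Z\|_\infty^2\|\nabla b\|_2^2+\|Z\|_4^2\|\nabla z\|_4^2\lesssim\eps_0^2.
$$
Hence $D(t)\lesssim\|v(t)\|_4^4+\eps_0^2$, and $\int_0^1D\lesssim Q\lesssim\Theta$.
\end{proof}

\subsection{Controlling the increment after a quiet time}
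Extend $\phi$ by zero, and let $\phi^*$ be its Hardy--Littlewood maximal function. By Lemma~\ref{L:quiet}, the weak $(1,1)$ inequality, and Chebyshev's inequality, there is $\tau\in[\sigma,2\sigma]$ with
$$
\phi^*(\tau)^2+D(\tau)\lesssim\sigma^{-2}\Theta.
$$
Let $d=f(1)-f(\tau)$. Using \eqref{disp} and \eqref{basic}, and splitting dyadically in $t-s$, we get
\begin{equation}\label{dd}
\begin{aligned}
|\langle f(\tau)-f(0),d\rangle|&\lesssim\int_0^\tau\!\!\int_\tau^1\frac{\phi(s)\phi(t)}{(t-s)^{49/25}}\,dt\,ds\\
&\lesssim\sum_{n\ge0}2^{49n/25}\bigl(2^{-n}\phi^*(\tau)\bigr)^2\lesssim\sigma^{-2}\Theta.
\end{aligned}
\end{equation}

Write $f(0)=\zeta+w+y_0$, where $y_0=y(0,J_0)$. Then $\|w\|_2^2\le\eps_0$ by Lemma~\ref{L:act}(iii). Parts (i) and (ii) of the same lemma, together with \eqref{basic}, show that
$$
|\langle\zeta,d\rangle|+|\langle y_0,d\rangle|\lesssim E^2\Lambda^{-1}+E\Lambda K^{-1}\sigma^{-2},
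$$
which is negligible. Conservation of energy and \eqref{dd} now give
\begin{align*}
\|d\|_2^2&=\|f(1)\|_2^2-\|f(\tau)\|_2^2-2\langle f(\tau),d\rangle\\
&\le\tfrac12D(\tau)+2\eps_0^{1/2}\|d\|_2+C\sigma^{-2}\Theta.
\end{align*}
So $\|d\|_2^2\lesssim\sigma^{-2}\Theta$. Set
$$
g:=w+d,\qquad h:=y_0+f(\tau)-f(0).
$$
Then $f(1)=\zeta+h+g$, and \eqref{g} holds. Since $\tau\le2\sigma\le\frac23$, the bounds \eqref{h} follow from Lemma~\ref{L:act}, \eqref{disp}, and \eqref{basic}. This proves Proposition~\ref{P:two}. \qed

\section{The induction argument}\label{S:ind}

We draw two consequences from Proposition~\ref{P:two}. The first is the source of the exponent in Theorem~\ref{main}.

\begin{corollary}[Energy lost between two concentrations]\label{C:loss}
There is an absolute constant $0<c_0\le\delta_0/2$ with the following property. Let $\delta_0\le H\le2E$ and $\cA(J)\le H$. If $J_0,J_1\subset J$ are intervals with $\cA(J_i)>H-c_0H^{1/80}$, then
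$$
\dist(J_0,J_1)<K\max(|J_0|,|J_1|).
$$
\end{corollary}

\begin{proof}
Suppose not. Let $\eps=c_0H^{1/80}$, so that $\delta\le\eps\le H/2$ for $E$ large. Choose $t_i\in J_i$ with $\kappa(t_i,J_i)>H-\eps$. Then $\kappa(t_i,J)-\kappa(t_i,J_i)\le\eps$. After relabeling, translating, and rescaling, we may assume $t_0=0$ and $t_1=1$, in which case $|J_i|\le1/K$.

Apply Proposition~\ref{P:two} with $\eps_0=\eps_1=\eps$ and $\sigma=\frac13$. By Lemma~\ref{L:act}(ii) and (iv),
$$
\kappa(1,J_1)\lesssim\|g\|_2^2+E\Lambda/K\lesssim\eta H+\eta^{-24}c_0H+E\Lambda/K.
$$
Here we used that $H\ge\delta_0$ and that $\delta_0$ is absolute. Choose $\eta$ small, then $c_0$ small, and then $E$ large. We obtain $\kappa(1,J_1)\le H/2$, contrary to the choice of $t_1$.
\end{proof}

The second consequence disposes of ranges of scales that carry almost no energy, however long they are.

\begin{corollary}[Empty scales]\label{C:gap}
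If $t_0\in J_0\subset J\subset I$ and $\kappa(t_0,J)-\kappa(t_0,J_0)\le\delta$, then
$$
\cS\bigl(\{t\in J:|t-t_0|\ge K|J_0|\}\bigr)\le2.
$$
\end{corollary}

\begin{proof}
Normalize $t_0=0$ and $|J_0|=1/K$. By time reversal it suffices to show that $\cS(J')\le1$ for $J'=J\cap[1,\infty)$, and we may assume that $J'$ has positive length. Apply Proposition~\ref{P:two} with
$$
H=\eps_1=2E,\qquad\eps_0=\delta,\qquad\sigma=E^{-4},\qquad\eta=E^{-10}.
$$
The hypothesis at time $1$ holds for any sufficiently short $J_1$, because $0\le\kappa\le2E$. Since $\eps\le E^{-249}$, we get $\|g\|_2^2\lesssim E^{-1}$. For $h'=\zeta(0,J)+h$, Lemma~\ref{L:act}(ii) and \eqref{h} give
$$
\|h'\|_2^5\,\|e^{it\Delta}h'\|_{L^1_tL^\infty_x(J'\times\R^4)}\lesssim E^{5/2}(E/\Lambda+E^{-3})\lesssim E^{-1/2}.
$$
Lemma~\ref{L:small} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let
$$
\mathcal M(H):=\sup\{\cS(J):J\subset I,\ \cA(J)\le H\}.
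$$
This function is finite and nondecreasing, and $\cS(I)=\mathcal M(2E)$. By \eqref{base}, $\mathcal M(\delta_0)\le1$. We claim that for $\delta_0<H\le2E$,
\begin{equation}\label{rec}
\mathcal M(H)\le E^C\bigl(1+\mathcal M(H')\bigr),\qquad H':=H-c_0H^{1/80}.
\end{equation}

Fix $J$ with $\cA(J)\le H$. Call a subinterval \emph{light} if its active energy is at most $H'$, and \emph{heavy} otherwise. We may assume that $J$ is heavy. Since $u$ is Schwartz, Lemma~\ref{L:act}(iv) with $g=0$ shows that all sufficiently short intervals are light. So the infimum $T$ of the lengths of heavy intervals is positive. Choose a heavy $J_*$ with $|J_*|\le2T$, and a time $t_*\in J_*$. For $n\ge0$ put
$$
R_n:=4T(2K)^n,\qquad J_n:=J\cap[t_*-R_n,t_*+R_n],
$$
and let $J_{-1}=\emptyset$.

Each set $J_{n+1}\setminus J_n$, $n\ge-1$, is covered by $O(K^2)$ light intervals. Indeed, $J_1$ is covered by $O(K)$ intervals of length less than $T$. For $n\ge1$, cover $J_{n+1}\setminus J_n$ by $O(K^2)$ subintervals of its closure, each of length at most $R_n/(2K)$. These lie at distance at least $R_n/2\ge K|J_*|$ from $J_*$, so they are light by Corollary~\ref{C:loss}.

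Take $n_*$ with $J_{n_*}=J$. By Lemma~\ref{L:act}, the sequence $\kappa(t_*,J_n)$ is nondecreasing and takes values in $[0,2E]$. We can therefore split $\{0,\dots,n_*\}$ into $O(E/\delta)$ blocks of consecutive integers, on each of which this sequence varies by at most $\delta$.

Let $\{n',\dots,n''\}$ be one of the blocks. Since $K|J_{n'}|\le R_{n'+1}$, Corollary~\ref{C:gap} applied to $J_{n'}\subset J_{n''}$ gives $\cS(J_{n''}\setminus J_{n'+1})\le2$. The set $J_{n'+1}\setminus J_{n'-1}$ is covered by $O(K^2)$ light intervals. Thus
$$
\cS(J_{n''}\setminus J_{n'-1})\lesssim1+K^2\mathcal M(H').
$$
Summing over the blocks proves \eqref{rec}.

By concavity, passing from $H$ to $H'$ lowers $H^{79/80}$ by at least $\frac{79}{80}c_0$. Starting from $H=2E$, we therefore reach $H\le\delta_0$ after $O(E^{79/80})$ applications of \eqref{rec}. Each costs a fixed power of $E$, and so $\cS(I)\le\exp(CE^{79/80}\log E)$.
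\end{proof}

\section{Remarks}\label{S:rem}

The estimate \eqref{bound} passes to the other critical Strichartz norms.

\begin{corollary}
Let $u$ be as in Theorem~\ref{main}. If $2\le q_1\le\infty$ and $\frac1{q_1}+\frac2{r_1}=1$, then
$$
\|\nabla u\|_{L^{q_1}_tL^{r_1}_x(\R\times\R^4)}\le\exp\bigl(CE^{79/80}\log E\bigr).
$$
Moreover, $e^{-it\Delta}u(t)$ converges in $\dot H^1$ as $t\to\pm\infty$.
\end{corollary}

\begin{proof}
Split $\R$ into $O(1+\cS(\R))$ intervals, the first and last unbounded, on each of which $\|u\|_{L^6_{t,x}}$ is below a small absolute constant. We have
$$
\|\nabla F\|_{L^2_tL^{4/3}_x}\lesssim\|u\|_{L^6_{t,x}}^2\|\nabla u\|_{L^6_tL^{12/5}_x}.
$$
So on each interval the Strichartz estimates bound the norms in question by $CE^{1/2}$. Summing gives the first claim. It also gives $\nabla F\in L^2_tL^{4/3}_x(\R\times\R^4)$, and the second claim follows from Duhamel's formula.
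\end{proof}

The natural remaining question, raised in \cite[Section 8]{RV}, is whether $\cS(\R)\le E^C$ for all data of energy at most $E$. We neither prove nor disprove this. The exponent $79/80$ has not been optimized. It comes from $B\lesssim\eps^{8/3}$ in \eqref{QB} and from the power $B^{30}$ in Proposition~\ref{P:nonlin}. A loss $cH^\alpha$ with $\alpha<1$ in Corollary~\ref{C:loss} would give the bound $\exp(CE^{1-\alpha}\log E)$. Even a loss proportional to $H$ would give only $\exp(C\log^2E)$ by the argument of Section~\ref{S:ind}, so a polynomial bound would also require a sharper count of the light intervals.

\end{document}
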